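\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\M}}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}

\title{A non-vanishing theorem for subvarieties of moduli spaces of Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed subvariety of $\M_g$ of codimension at most $g-2$ has nonzero rational cohomology class. In the moduli space of stable Riemann surfaces with at most $k$ rational components, the same holds up to codimension $g-1+k$ for subvarieties not contained in the boundary. Both bounds are optimal, and they are the numbers that occur in the conjectures of Looijenga and Roth-Vakil. As a consequence, closed subvarieties of $\M_{g,n}$ whose codimensions add up to at most $(g-1)/3$ always have a common point.
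\end{abstract}

\maketitle

\section*{Introduction}

The moduli space $\M_g$ of Riemann surfaces of genus $g\geq 2$ has dimension $3g-3$ and is not compact, but in several respects it resembles a projective variety of dimension $g-2$. Such a resemblance has two sides: things should vanish beyond degree $g-2$, and things should be positive up to degree $g-2$.

The first side has a long history. Diaz \cite{diaz} proved that complete subvarieties of $\M_g$ have dimension at most $g-2$, and Looijenga \cite{looijenga:taut} proved that its tautological ring vanishes above that degree. Ionel \cite{ionel} and Graber and Vakil \cite{graber-vakil} extended the vanishing to the moduli space $\M^{\leq k}_{g,n}$ of stable $n$-pointed Riemann surfaces with at most $k$ rational components (components of geometric genus $0$). There, the tautological classes vanish above degree $g-1+k$. The following geometric explanation has been proposed, see \cite{roth-vakil}.

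\begin{conjecture}[Looijenga, Roth-Vakil]\label{conj}
The coarse space of $\M_g$ can be stratified by $g-1$ affine varieties. For $n>0$, the coarse space of $\M^{\leq k}_{g,n}$ can be stratified by $g+k$ affine varieties.
\end{conjecture}

Harer \cite{harer:virtual} for $\M_g$, and Mondello \cite{mondello} for the partial compactifications, established the bounds on the cohomological dimension that the conjecture predicts.

This paper is about the second side. We do not prove Conjecture~\ref{conj}. What we prove is that, exactly up to the same numbers, these open moduli spaces share a basic property of projective varieties: subvarieties are never homologous to zero.

\begin{theorem}\label{thm:intro}
Let $g\geq 2$ and $n,k\geq 0$. Let $Z$ be a closed subvariety of one of the moduli spaces below, and assume that $Z$ meets $\M_{g,n}$. If the codimension of $Z$ is in the indicated range, then the rational cohomology class of $Z$ in that moduli space is not zero.
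\begin{center}
\begin{tabular}{c|c}
Moduli space & codimension of $Z$\\
\hline
$\M_{g,n}$ & at most $g-2$\\
$\M^{\leq k}_{g,n}$ & at most $g-1+k$
\end{tabular}
\end{center}
\end{theorem}

In particular, $Z$ is not rationally equivalent to zero. Nothing is assumed about the singularities of $Z$, and its class need not be tautological. The result is a converse to the vanishing theorems quoted above, and those theorems show that it fails in the next codimension (see Appendix~\ref{app}).

In low degree the cohomology of $\M_{g,n}$ is a polynomial ring, by the theorem of Madsen and Weiss \cite{madsen-weiss}, and so it has no zero divisors. Thus Theorem~\ref{thm:intro} has the following consequence, reminiscent of the theorems of B\'ezout and Lefschetz for projective space.

\begin{corollary}\label{cor:intro}
Let $g\geq 2$ and $n\geq 0$.
\begin{itemize}
\item[(a)] Closed subvarieties $Z_1,\dots,Z_r$ of $\M_{g,n}$ whose codimensions add up to at most $(g-1)/3$ have a common point in $\M_{g,n}$.
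\item[(b)] If $Z\subset\M_{g,n}$ is a closed subvariety of codimension $c$, then $H^i(\M_{g,n};\Q)\to H^i(Z;\Q)$ is injective for $i+2c\leq (2g-2)/3$.
\end{itemize}
\end{corollary}

We do not know whether $(g-1)/3$ can be replaced by $g-2$ in (a).

For divisors in $\M_g$, Theorem~\ref{thm:intro} is classical, since the boundary of the Satake compactification has codimension two. In higher codimension, the earlier results known to us concern particular cycles and rest on the evaluation of Hodge integrals. The model is Faber's observation \cite{faber} that $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\Mbar_g$, and can therefore detect classes on $\M_g$ such as $\kappa_{g-2}$ or the hyperelliptic locus. Products of $\lambda_g\lambda_{g-1}$ with $\psi$ classes serve the same purpose on $\M_{g,n}$ in \cite{bsz}, and the positivity of Hodge integrals over the whole moduli space is studied in \cite{lorentzian}. For an arbitrary subvariety there is no integral that one can evaluate, and we replace the computation by a pointwise argument.

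The proof has three steps. Let $\E$ be the Hodge bundle. First, a general pencil of abelian differentials detects as many directions as possible in any given space of infinitesimal deformations (Proposition~\ref{prop:pencil}). Second, by the formula of Keel and Sadun \cite{keel-sadun} for the Segre forms of $\E$, this implies that the Chern classes $c_m(\E\oplus\E)$, with $m\leq 2g-1$, are strictly positive on all subvarieties not contained in the boundary (Proposition~\ref{prop:positive}). Third, these classes, multiplied by $\psi$ classes, vanish on the strata with many rational components (Proposition~\ref{prop:strata}). As in \cite{mondello}, every rational component shifts the relevant count by one.

The idea of reading the positivity of Hodge classes off the rank of the Kodaira-Spencer map is taken from \cite{keel-sadun}, where one differential at a time is used to study complete subvarieties of $\mathcal{A}_g$. The same rank condition appears in \cite{acz}. The main new point is the statement about pencils, which is special to Jacobians.

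\section{Pencils of differentials and the Hodge bundle}\label{sec:hodge}

We work over $\C$ with $g\geq 2$, and cohomology has rational coefficients. A \emph{subvariety} is always closed and irreducible.

Let $C$ be a compact Riemann surface of genus $g$ with canonical bundle $K$, and let $V=H^0(C,K)$. The space of infinitesimal deformations $H^1(C,T_C)$ is dual to $H^0(C,K^2)$. For $\xi\in H^1(C,T_C)$ and $\omega\in V$, the product $\xi\omega\in H^1(C,\mathcal{O}_C)=V^\vee$ is the functional $\varphi\mapsto\xi(\omega\varphi)$. The map $\xi\mapsto(\omega\mapsto\xi\omega)$ is the differential of the period map.

\begin{proposition}\label{prop:pencil}
Let $T\subseteq H^1(C,T_C)$ be a linear subspace. If $C$ is hyperelliptic, assume that the hyperelliptic involution acts trivially on $T$. Then there are $\omega,\omega'\in V$ such that
\[
T\longrightarrow V^\vee\oplus V^\vee,\qquad \xi\longmapsto(\xi\omega,\xi\omega')
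\]
has rank at least $\min\{\dim T,\,2g-1\}$.
\end{proposition}

\begin{proof}
After enlarging or shrinking $T$, we can assume that $\dim T=2g-1$. The annihilator $N\subset H^0(C,K^2)$ of $T$ then has dimension $g-2$, and the map above is injective if and only if
\begin{equation}\label{eq:span}
N+\omega V+\omega' V=H^0(C,K^2).
\end{equation}

Suppose that $C$ is hyperelliptic, with equation $y^2=f(x)$. Then $T$ is the whole invariant subspace and $N$ consists of the anti-invariant quadratic differentials. The invariant ones are spanned by $x^i(dx/y)^2$ for $0\leq i\leq 2g-2$. So \eqref{eq:span} holds with $\omega=dx/y$ and $\omega'=x^{g-1}dx/y$.

Suppose now that $C$ is not hyperelliptic, so that $g\geq 3$. We will use twice the following observation.
\begin{itemize}
\item[$(*)$] Let $A\times A\to B$ be a bilinear map of finite-dimensional vector spaces such that $aa'\neq0$ whenever $a,a'\neq 0$. If $L\subseteq B$ is a subspace with $\dim L<\dim A$, then $L\cap aA=0$ for general $a\in A$.
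\end{itemize}
Indeed, the induced morphism $\PP(A)\times\PP(A)\to\PP(B)$ pulls $\mathcal{O}(1)$ back to the ample bundle $\mathcal{O}(1,1)$, and so it is finite. Hence the preimage of $\PP(L)$ has dimension less than $\dim\PP(A)$ and cannot dominate the first factor.

Choose a general $\omega\in V$. By $(*)$ applied to $V\times V\to H^0(C,K^2)$, we have $N\cap\omega V=0$. By the general position theorem \cite[Chapter III, \S1]{acgh}, the divisor $D$ of $\omega$ consists of $2g-2$ distinct points of the canonical curve, any $g-1$ of which are linearly independent.

Restriction to $D$ identifies $A=V/\C\omega$ with a subspace of $H^0(K|_D)$ of dimension $g-1$. It also identifies $B=H^0(C,K^2)/\omega V$ with a subspace of $H^0(K^2|_D)$ of dimension $2g-3$. A nonzero element of $A$ vanishes at no more than $g-2$ points of $D$. So the product of two nonzero elements vanishes at no more than $2g-4$ points, and it is not zero in $B$.

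The image $L\subset B$ of $N$ has dimension $g-2<\dim A$. By $(*)$, there is $\omega'\in V$, nonzero in $A$, such that $L\cap\omega'A=0$. Then $L\oplus\omega'A$ has dimension $(g-2)+(g-1)=\dim B$, which proves \eqref{eq:span}.
\end{proof}

Let $\E$ be the Hodge bundle on the Deligne-Mumford compactification $\Mbar_{g,n}$, and let $\lambda_i=c_i(\E)$. Mumford's relation \cite{mumford} reads
\begin{equation}\label{eq:mumford}
c(\E)\,c(\E^\vee)=1,\qquad\text{and in particular}\qquad\lambda_g^2=0 .
\end{equation}
It holds in every positive genus. We set
\[
\mu_m:=c_m(\E\oplus\E)=\sum_{a+b=m}\lambda_a\lambda_b .
\]
Thus $\mu_0=1$ and $\mu_{2g-1}=2\lambda_g\lambda_{g-1}$.

Given a subvariety $Z\subseteq\M_{g,n}$, we denote by $\ol{Z}$ its closure in $\Mbar_{g,n}$. A \emph{model} of $Z$ is a smooth projective variety $\ol{S}$ with a family of stable pointed curves, such that $\ol{S}$ maps generically finitely onto $\ol{Z}$ and the singular fibers lie exactly over a divisor with simple normal crossings. Models exist by resolution of singularities, because $\Mbar_{g,n}$ has a finite cover which is a smooth projective variety \cite{looijenga:prym,boggi-pikaart}. Intersection numbers on $\ol{Z}$ and on $\ol{S}$ agree up to a positive factor.

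\begin{proposition}\label{prop:positive}
Let $Z\subseteq\M_g$ be a subvariety of dimension $e$. For $0\leq m\leq\min\{e,2g-1\}$,
\[
\int_{\ol{Z}}\mu_m\,\lambda_1^{e-m}>0 .
\]
\end{proposition}

\begin{proof}
Let $\ol{S}$ be a model of $Z$ and let $S\subseteq\ol{S}$ be the locus of smooth fibers. Endow $\E|_S$ with the Hodge metric. Let $\sigma_a$ be the component of type $(a,a)$ of the inverse of the total Chern form of $\E^\vee|_S$.

The local monodromies along $\ol{S}\setminus S$ are unipotent, and $\E$ is the canonical extension of $\E|_S$. In this situation a polynomial of top degree in the Chern forms of $\E|_S$ is integrable on $S$, and its integral is the corresponding Chern number of $\E$ on $\ol{S}$ (see \cite[\S5]{cks} and \cite[\S5]{kollar}). By \eqref{eq:mumford}, we obtain
\begin{equation}\label{eq:integral}
\int_{\ol{S}}\mu_m\lambda_1^{e-m}=\sum_{a+b=m}\int_S\sigma_a\wedge\sigma_b\wedge\sigma_1^{e-m}.
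\end{equation}

For $s\in S$ and $\omega\in\E_s$, let $q_\omega$ be the semipositive $(1,1)$-form on $T_sS$ associated with the Hermitian form $\xi\mapsto\|\xi\omega\|^2$, where $\xi$ acts through the Kodaira-Spencer map. By \cite[Theorem 2.3 and Corollary 2.4]{keel-sadun}, there are positive constants $\gamma_a$ such that
\[
\sigma_a(s)=\gamma_a\int_{\|\omega\|=1}q_\omega^a\,d\omega ,
\]
where $d\omega$ is the invariant measure on the unit sphere of $\E_s$. So the integrand in \eqref{eq:integral} is equal at $s$ to
\begin{equation}\label{eq:average}
\sum_{a+b=m}\gamma_a\gamma_b\iint q_\omega^a\wedge q_{\omega'}^b\wedge\sigma_1^{e-m}\,d\omega\,d\omega' .
\end{equation}
A product of $e$ semipositive $(1,1)$-forms is a nonnegative multiple of the volume form. Therefore \eqref{eq:average} is nonnegative everywhere, and it is enough to show that it is positive at one point.

Let $s\in S$ be general, with fiber $C$. The Kodaira-Spencer map embeds $T_sS$ in $H^1(C,T_C)$. If $C$ is hyperelliptic, then so are all the fibers over $S$, and the involution acts trivially on $T_sS$. Hence Proposition~\ref{prop:pencil} applies to every subspace of $T_sS$. Applied to lines, it shows that $\sigma_1(s)$ is positive definite. Applied to $T_sS$, it gives unit vectors $\omega,\omega'$ such that $q_\omega+q_{\omega'}$ has rank at least $m$. Then
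\[
(q_\omega+q_{\omega'})^m\wedge\sigma_1^{e-m}>0,
\]
so $q_\omega^a\wedge q_{\omega'}^b\wedge\sigma_1^{e-m}>0$ for some $a+b=m$. This persists for nearby pairs $(\omega,\omega')$, and so \eqref{eq:average} is positive at $s$.
\end{proof}

\section{Subvarieties of partial compactifications}\label{sec:main}

To treat both cases of Theorem~\ref{thm:intro} together, we set $\M^{\leq -1}_{g,n}:=\M_{g,n}$. A stable curve has at most $2g-2+n$ components. For $k=2g-2+n$ we therefore have $\M^{\leq k}_{g,n}=\Mbar_{g,n}$, and $g-1+k$ is its dimension. So there is no loss in assuming
\[
-1\leq k\leq 2g-2+n .
\]

\begin{definition}
Let $d=2g-2+n-k$, and write $d=m+t$ with $t=\min\{d,n\}$. Then $m=\max\{0,d-n\}$ lies between $0$ and $2g-1$. We define
\[
\alpha_k:=\mu_m\,\psi_1\cdots\psi_t\in H^{2d}(\Mbar_{g,n}),
\]
where $\psi_i$ is the class of the cotangent line at the $i$-th marked point.
\end{definition}

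Notice that a subvariety has codimension at most $g-1+k$ if and only if its dimension is at least $d$.

It is convenient to fix a polarization. Let $\pi$ be the universal curve over $\Mbar_{g,n}$, with sections $p_1,\dots,p_n$. Set $\omega_{\log}=\omega_\pi(p_1+\dots+p_n)$ and $\mathcal{F}=\pi_*(\omega_{\log}^{\otimes2})$. This is a vector bundle whose formation commutes with base change. By Grothendieck-Riemann-Roch,
\[
H:=c_1(\mathcal{F})=\lambda_1+\kappa_1,\qquad\text{where}\quad\kappa_1=\pi_*\big(c_1(\omega_{\log})^2\big).
\]
The class $\kappa_1$ is ample and the classes $\lambda_1$ and $\psi_i$ are nef \cite{cornalba}. In particular, $H$ is ample.

\begin{proposition}\label{prop:degree}
If $Z\subseteq\M_{g,n}$ is a subvariety of dimension $e\geq d$, then
\[
\int_{\ol{Z}}\alpha_k\,H^{e-d}>0 .
\]
\end{proposition}

\begin{proof}
The bundle $\E$ is nef \cite{fujita}. So $\mu_m$ is nonnegative on every effective cycle of dimension $m$ \cite[Theorem 8.2.1]{lazarsfeld}. Approximating nef classes by ample ones, we obtain
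\begin{equation}\label{eq:nef}
\int_W\mu_m\,L_1\cdots L_r\geq0
\end{equation}
for every effective cycle $W$ of dimension $m+r$ and all nef divisor classes $L_1,\dots,L_r$.

Let $Z_0\subseteq\M_g$ be the closure of the image of $Z$, and let $e_0$ be its dimension. Then $e_0\geq e-n\geq d-n$, and so $e_0\geq m$. The push-forward of $H^{e-e_0}\cap[\ol{Z}]$ to $\Mbar_g$ is a positive multiple of $[\ol{Z}_0]$, and $\E$ is pulled back from $\Mbar_g$. Thus Proposition~\ref{prop:positive} gives
\[
\int_{\ol{Z}}\mu_m\,\lambda_1^{e_0-m}H^{e-e_0}>0 .
\]
Since $aH-\lambda_1$ is nef for large $a$, it follows from \eqref{eq:nef} that
\begin{equation}\label{eq:H}
\int_{\ol{Z}}\mu_m\,H^{e-m}>0 .
\end{equation}

It remains to replace $t$ factors $H$ by $\psi$ classes, which we do by the usual Wronskian argument. Let $\ol{S}$ be a model of $Z$ and fix $1\leq i\leq n$. On $\ol{S}$, let $\mathcal{F}_b\subseteq\mathcal{F}$ be the subsheaf of sections that vanish to order at least $b$ along $p_i$. It is zero for large $b$. The bundle $\omega_{\log}$ is trivial along $p_i$, so $\mathcal{F}_b/\mathcal{F}_{b+1}$ injects into the $b$-th power of the cotangent line at $p_i$. If this quotient is not zero, its first Chern class is therefore $b\psi_i$ minus an effective (possibly zero) divisor. Summing over $b$, we find an integer $B_i$ such that
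\[
B_i\psi_i-H\quad\text{is effective on }\ol{S}.
\]
Moreover $B_i>0$, because $\mathcal{F}$ has rank at least two.

Applying \eqref{eq:nef} to this effective divisor, we get, for $1\leq i\leq t$,
\[
B_i\int_{\ol{S}}\mu_m\,\psi_1\cdots\psi_i\,H^{e-m-i}\ \geq\ \int_{\ol{S}}\mu_m\,\psi_1\cdots\psi_{i-1}\,H^{e-m-i+1}.
\]
The conclusion follows from \eqref{eq:H} by induction on $i$.
\end{proof}

Now we restrict $\alpha_k$ to the boundary. Let $\tau$ be a topological type of stable $n$-pointed curves of genus $g$. Suppose that the components $v$ of the normalization have genus $g_v$ and carry $n_v$ special points, that is, marked points and preimages of nodes. The closure of the corresponding stratum is the image of the gluing map
\[
\iota_\tau:\prod_v\Mbar_{g_v,n_v}\longrightarrow\Mbar_{g,n},
\]
and $\sum_v(2g_v-2+n_v)=2g-2+n$.

\begin{proposition}\label{prop:strata}
If the curves of type $\tau$ do not belong to $\M^{\leq k}_{g,n}$, then $\iota_\tau^*\alpha_k=0$.
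\end{proposition}

\begin{proof}
Such curves are singular and have $r\geq k+1$ rational components. The class $\iota_\tau^*c(\E)$ is the product of the total Chern classes of the Hodge bundles of the factors. Hence $\iota_\tau^*\alpha_k$ is a sum of exterior products
\[
\prod_v\Big(\lambda_{a_v}\lambda_{b_v}\prod_{i\in I_v}\psi_i\Big),
\]
where $I_v$ is the set of markings $i\leq t$ that lie on $v$. The degrees $d_v=a_v+b_v+|I_v|$ add up to $d$. Suppose that one of these products is not zero.
\begin{itemize}
\item[-] If $g_v>0$, then $a_v+b_v\leq 2g_v-1$ by \eqref{eq:mumford}. Also $|I_v|\leq n_v-1$, because at least one special point of $v$ comes from a node. So $d_v\leq 2g_v-2+n_v$.
\item[-] If $g_v=0$, then $d_v\leq\dim\Mbar_{0,n_v}=n_v-3=(2g_v-2+n_v)-1$.
\end{itemize}
Summing over $v$, we get $d\leq 2g-2+n-r<2g-2+n-k=d$, a contradiction.
\end{proof}

We can now prove Theorem~\ref{thm:intro}, in a slightly stronger form.

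\begin{theorem}\label{thm:main}
Let $g\geq2$, $n\geq0$, $k\geq-1$ and $c\leq g-1+k$. Let $Z$ be a nonzero effective cycle of codimension $c$ on $\M^{\leq k}_{g,n}$, all of whose components meet $\M_{g,n}$. Then
\[
[Z]\neq0\quad\text{in}\quad H^{2c}(\M^{\leq k}_{g,n};\Q).
\]
\end{theorem}

\begin{proof}
The dimension $e$ of $Z$ is at least $d$. By Proposition~\ref{prop:degree}, applied to each component,
\begin{equation}\label{eq:deg}
\int_{\Mbar_{g,n}}[\ol{Z}]\,\alpha_k\,H^{e-d}>0 .
\end{equation}

Let $f:X\to\Mbar_{g,n}$ be a finite cover by a smooth projective variety. Let $Y\subset X$ be the preimage of the complement of $\M^{\leq k}_{g,n}$, and let $j:\widetilde{Y}\to X$ be the disjoint union of resolutions of the components of $Y$.

We claim that $j^*f^*\alpha_k=0$. Each component $Y'$ of $\widetilde{Y}$ maps into the image of some $\iota_\tau$ as in Proposition~\ref{prop:strata}. So there is a smooth projective variety $Y''$, surjecting onto $Y'$, whose map to $\Mbar_{g,n}$ factors through $\iota_\tau$. The class $\alpha_k$ vanishes on $Y''$, and $H^*(Y')\to H^*(Y'')$ is injective. This proves the claim.

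Suppose that $[Z]=0$. Then $f^*[\ol{Z}]$ restricts to zero on $X\setminus Y$. By a theorem of Deligne \cite[Corollaire 8.2.8]{deligne}, the kernel of $H^*(X)\to H^*(X\setminus Y)$ is the image of the Gysin map $j_*$. So $f^*[\ol{Z}]=j_*\beta$ for some $\beta\in H^*(\widetilde{Y})$, and
\[
f^*\big([\ol{Z}]\,\alpha_k\big)=j_*\big(\beta\cdot j^*f^*\alpha_k\big)=0 .
\]
This contradicts \eqref{eq:deg}.
\end{proof}

\begin{remark}
The theorem also holds for moduli spaces with level structures, because a finite map pushes the class of a subvariety forward to a positive multiple of the class of its image.
\end{remark}

The next statement relates the theorem to Conjecture~\ref{conj}. It implies that a closed affine subvariety of the coarse space of $\M^{\leq k}_{g,n}$ which meets $\M_{g,n}$ has codimension at least $g-1+k$.

\begin{corollary}
Let $Z\subseteq\M^{\leq k}_{g,n}$ be a subvariety of codimension $c$ that meets $\M_{g,n}$, where $-1\leq k\leq 2g-2+n$.
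\begin{itemize}
\item[(a)] If $D_1,\dots,D_r$ are effective ample divisors on $\Mbar_{g,n}$ and $c+r\leq g-1+k$, then $Z\cap D_1\cap\dots\cap D_r$ is not empty.
\item[(b)] If $c<g-1+k$, then every regular function on $Z$ is constant.
\end{itemize}
\end{corollary}

\begin{proof}
(a) If the intersection were empty, then $[Z][D_1]\cdots[D_r]$ would vanish on $\M^{\leq k}_{g,n}$. But a positive multiple of this class is represented by the intersection of $Z$ with general members of very ample multiples of the $D_i$. This is a nonzero effective cycle whose components meet $\M_{g,n}$, so Theorem~\ref{thm:main} applies.

(b) Let $e=\dim Z$, so that $e-1\geq d$. A nonconstant regular function extends to a morphism $\ol{S}\to\PP^1$ on a suitable model of $Z\cap\M_{g,n}$. The fiber over $\infty$ maps to the complement of $\M^{\leq k}_{g,n}$, and so $\alpha_kH^{e-1-d}$ has degree zero on it, by Proposition~\ref{prop:strata}. On a general fiber the degree is positive, by Proposition~\ref{prop:degree}. This is impossible, since the two fibers are homologous.
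\end{proof}

For Corollary~\ref{cor:intro} we need the stable cohomology of $\M_{g,n}$. The following statement combines Harer's stability theorem \cite{harer:stability}, in the range obtained by Boldsen \cite{boldsen} and Randal-Williams \cite{rw}, with the theorem of Madsen and Weiss and with Looijenga's treatment of marked points \cite{looijenga:stable}.

\begin{theorem}[\cite{madsen-weiss}]\label{thm:stable}
The homomorphism of graded rings
\[
R:=\Q[\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots]\longrightarrow H^*(\M_{g,n};\Q)
\]
is bijective in cohomological degrees at most $(2g-2)/3$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
An integer $c\leq(g-1)/3$ satisfies $c\leq g-2$. By Theorems~\ref{thm:main} and~\ref{thm:stable}, the class of a subvariety of such a codimension is the image of a nonzero homogeneous element of $R$.

(a) Since $R$ is an integral domain, $[Z_1]\cdots[Z_r]$ is the image of a nonzero element of degree at most $(2g-2)/3$, and so it is not zero. This product lifts to the cohomology with supports in $Z_1\cap\dots\cap Z_r$. Hence the intersection is not empty.

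(b) Let $\beta\in H^i(\M_{g,n})$ be nonzero. For the same reason $\beta\cdot[Z]\neq0$. By the projection formula, $\beta$ cannot restrict to zero on $Z$.
\end{proof}

In particular, a closed algebraic subset of $\M_{g,n}$ is connected as soon as all its components have codimension at most $(g-1)/6$.

\appendix
\section{About the optimality of the bounds}\label{app}

We check that neither hypothesis of Theorem~\ref{thm:main} can be relaxed.

\begin{proposition}
Let $k\geq-1$ and $g+k\leq 3g-3+n$. Then $\M^{\leq k}_{g,n}$ contains a subvariety of codimension $g+k$ that meets $\M_{g,n}$ and has zero class.
\end{proposition}

\begin{proof}
Let $k\geq0$. The class $H^{g+k}$ is tautological, so it vanishes on $\M^{\leq k}_{g,n}$ by \cite{graber-vakil}. Intersect $g+k$ general members of a very ample multiple of $H$. If the intersection has positive dimension, it is irreducible by Bertini's theorem and it has the required properties. If it is finite, any one of its points will do.

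For $k=-1$, we apply the same construction to $\M_g$ with $g-1$ divisors, using \cite{looijenga:taut}, and we take the preimage in $\M_{g,n}$.
\end{proof}

\begin{proposition}
For $g\geq3$, the boundary of $\M^{\leq0}_g$ contains a subvariety of codimension $2\leq g-1$ in $\M^{\leq0}_g$ whose class is zero.
\end{proposition}

\begin{proof}
Fix a smooth elliptic curve $E$ and consider the image of $\{E\}\times\Mbar_{g-1,1}$ in $\Mbar_g$. It has codimension two and it meets $\M^{\leq0}_g$. Its class is a multiple of the class of the locus obtained by replacing $E$ with the nodal cubic. All the curves in this second locus have a rational component. So the class restricts to zero on $\M^{\leq0}_g$.
\end{proof}

\end{document}
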